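\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\red}{\mathrm{red}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Singularities of Small Multiplicity]
{A Complete Intersection Theorem for Singularities of Small Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

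\begin{abstract}
Let $(X,x)$ be a normal isolated complex singularity of dimension $n$ and multiplicity $d$. We prove that $(X,x)$ is a complete intersection whenever $n>2d\log_2d$. This is the local counterpart of the theorem of Barth, Van de Ven and Hartshorne on projective manifolds of small degree, and the bound is optimal up to a logarithmic factor. More generally, on a normal variety whose multiplicities are at most $d$, every component of the non-complete-intersection locus has codimension at most $2d\log_2d$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a Noetherian local ring $(S,\fm)$, we write $S^\circ:=\Spec S\setminus\{\fm\}$.

\medskip

A complex projective manifold is a complete intersection once its dimension is large compared with its degree. This was proved by Hartshorne \cite{Har74} and by Barth--Van de Ven \cite{BV74,Bar75}, and another effective bound was given by Bertram--Ein--Lazarsfeld \cite{BEL91}. Hartshorne \cite{Har74} also proposed finding the counterparts of such statements in local algebra. Passing to cones replaces manifolds by isolated singularities and the degree by the multiplicity, and leads to the following problem.

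\begin{quote}
\emph{Is a normal isolated singularity a complete intersection once its dimension is large compared with its multiplicity?}
\end{quote}

The difficulty is to prove that the singularity is Cohen--Macaulay. Normality gives only depth two. Moreover, unlike projective manifolds of given degree and dimension, singularities of given multiplicity and dimension do not form a bounded family.

The earlier local results that we know assume more. Huneke proved that a complete local ring containing a field is Cohen--Macaulay if it has multiplicity at most $d$ and satisfies Serre's condition $(S_d)$ \cite{Hun82}; see also his criteria for complete intersections \cite{Hun85}. Flenner proved Babylonian tower theorems on the punctured spectrum, where the objects are assumed to extend to higher dimensions \cite{Fle85}. The problem also includes, by taking cones, the study of branched coverings of $\PP^n$ of small degree. For these, Lazarsfeld proved a Barth-type theorem and described the case of degree three \cite{Laz80}.

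\medskip

For a local ring $S$ of multiplicity $d$, we put
$$ \epsilon(S):=\min\{\operatorname{embdim}S-\dim S,\ \lfloor\log_2d\rfloor\}. $$
The following theorem answers the question affirmatively. It allows complete intersection singularities away from the closed point.

\begin{theorem}\label{thm: main}
Let $S$ be a local ring essentially of finite type over a field of characteristic zero, of dimension $n$ and multiplicity $d\geq2$. Assume that $\operatorname{depth}S\geq2$ and that every local ring of $S^\circ$ is a complete intersection. If
$$ n\geq2\epsilon(S)(d-1)+3, $$
then $S$ is a complete intersection. In particular, this holds if $n>2d\log_2d$.
\end{theorem}

For every $d\geq3$ the conclusion fails in dimension $d+1$; see Remark~\ref{rem: sharpness}. Thus the bound is optimal up to a logarithmic factor. We do not know whether that factor can be removed.

Theorem~\ref{thm: main} is deduced from a statement in positive characteristic. Throughout, $k$ is an algebraically closed field, and a \emph{complete local $k$-algebra} is Noetherian with residue field $k$.

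\begin{theorem}\label{thm: char p}
For every $d\geq2$ there is an integer $p_0(d)>0$ with the following property. Let $\operatorname{char}k\geq p_0(d)$, and let $S$ be a complete local $k$-algebra of dimension $n$ and multiplicity $d$. Assume that $\operatorname{depth}S\geq2$, that every local ring of $S^\circ$ is a complete intersection, and that $n\geq2\epsilon(S)(d-1)+3$. Then $S$ is a complete intersection.
\end{theorem}

The proof rests on a triviality criterion for vector bundles. A \emph{finite extension} of a complete local domain $B$ is a domain $B'\supseteq B$ which is a finite $B$-module; it is again complete and local. We call a vector bundle or a torsor on $B^\circ$ \emph{virtually trivial} if it becomes trivial on $B'^\circ$ for some finite extension $B'$.

\begin{theorem}\label{thm: criterion}
Let $\operatorname{char}k>0$, let $R:=k[[t_1,\ldots,t_n]]$, and let $B:=R/\fp$ be a domain of dimension $z$.
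\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.5em]
\item Assume that $z\geq3$. A vector bundle on $R^\circ$ whose restriction to $B^\circ$ is virtually trivial is itself trivial.
\item Assume that $2z\geq n+3$. Let $H$ be an affine group scheme of finite type over $k$ such that $H^0_{\red}$ is solvable. Then every fppf $H$-torsor on $B^\circ$ is virtually trivial.
\end{enumerate}
In particular, if $2z\geq n+3$, a vector bundle on $R^\circ$ which has a complete flag of subbundles over $B^\circ$ is trivial.
\end{theorem}

Part~(1) extends the restriction criterion of Horrocks \cite{Hor64}; compare Halic's criteria for ample subvarieties of projective varieties \cite{Hal14}. It is essential for us that nothing is assumed about the singularities or the depth of $B$.

To prove Theorem~\ref{thm: char p}, we regard $S$ as a family of finite algebras over a Noether normalization $R$. We pass to the locus in $R^\circ$ where the fiber is most degenerate. This locus has small codimension, and the family is a torsor there. Its structure group has solvable reduced identity component by a theorem of Schulze \cite{Sch10}, so Theorem~\ref{thm: criterion} applies.

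Several of these steps have precedents. Loci of maximal ramification were studied by Gaffney--Lazarsfeld \cite{GL80}, and Deopurkar--Patel \cite{DP16} used degenerate fibers to restrict the vector bundles that arise from covers. Our use of absolute integral closures follows Bhatt--de Jong \cite{BdJ14}, who treated restriction to a divisor. The first step in the proof of Theorem~\ref{thm: criterion}(2) is the local form of an argument of Fulton--Hansen \cite{FH79}.

\medskip

Finally, localization turns Theorem~\ref{thm: main} into a purity statement.

\begin{corollary}\label{cor: purity}
Let $X$ be a scheme of finite type over a field of characteristic zero which satisfies $(S_2)$. Let $\eta$ be a generic point of the locus where $X$ is not a local complete intersection, and let $d$ be the multiplicity of $\OO_{X,\eta}$. Then
$$ \dim\OO_{X,\eta}\leq2d\log_2d. $$
\end{corollary}

Section~\ref{sec: applications} treats analytic singularities and polarized varieties.

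\section{Preliminaries}

We use the following results. In (A) and (B), $B$ is a complete local $k$-algebra which is a domain of dimension $m$.

\begin{enumerate}[label=\textup{(\Alph*)},leftmargin=2.5em]
\item Let $\operatorname{char}k>0$, and let $B^+$ be the union of the finite extensions of $B$ in an algebraic closure of its fraction field. Then $H^i_\fm(B^+)=0$ for $i<m$ \cite{HH92}. Thus the sheaf $\OO^+$ associated with $B^+$ satisfies
$$ H^i(B^\circ,\OO^+)=0\qquad(1\leq i\leq m-2). $$
\item The completed tensor product $B\widehat\otimes_kB$ is a domain of dimension $2m$ \cite[7.5.7]{EGA}. If $f_1,\ldots,f_r\in\fm$ and $r\leq m-2$, then $(B/(f_1,\ldots,f_r))^\circ$ is connected \cite[XIII, Th\'eor\`eme~2.1]{SGA2}.
\item A regular local ring containing a field is a direct summand of each of its module-finite extension rings \cite{Hoc73}.
\end{enumerate}

The normalization of $B$ in a finite extension of its fraction field is a finite extension of $B$. Suppose that $m\geq2$ and that $Y$ is an integral scheme, finite and surjective over $B^\circ$. Then $B':=\Gamma(Y,\OO_Y)$ is contained in such a normalization. Hence $B'$ is a finite extension of $B$, and $Y=B'^\circ$.

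The commutative unital algebra structures on a free module of rank $d$ with a fixed basis are parametrized by an affine scheme of finite type over $\mathbb Z$ \cite{Poo08}. The group $\mathrm{GL}_d$ acts on it, and the stabilizer of an algebra $A$ is the group scheme $\Aut(A)$. Let $W_{d,e}$ be the invariant open subscheme on which each local factor of each geometric fiber is a complete intersection of embedding dimension at most $e$.

\begin{lemma}\label{lem: moduli}
Let $e\geq1$ and $W:=(W_{d,e})_k$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.5em]
\item The scheme $W$ is smooth of pure dimension $d^2$, and every orbit has codimension at most $e(d-1)$.
\item There is an integer $p_0(d)>0$ such that, if $\operatorname{char}k\geq p_0(d)$, then $\Aut(A)^0_{\red}$ is solvable for every $A\in W(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(1), deformations of complete intersections are unobstructed, so $W$ is smooth. For $A\in W(k)$ there is an exact sequence
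$$ 0\to\operatorname{Der}_k(A)\to\mathfrak{gl}_d\to T_AW\to T^1(A)\to0. $$
For a local factor $A_i=k[[x_1,\ldots,x_r]]/(f_1,\ldots,f_r)$, the spaces $\operatorname{Der}_k(A_i)$ and $T^1(A_i)$ are the kernel and cokernel of the Jacobian matrix $A_i^r\to A_i^r$. They have the same dimension, so $\dim T_AW=d^2$.

The identity component of $\Aut(A)$ preserves each $A_i$. An automorphism of $A_i$ is determined by the images of at most $e$ generators of its maximal ideal. Hence $\dim\Aut(A)\leq e(d-1)$, and this dimension is the codimension of the orbit of $A$.

For~(2), we start from characteristic zero. There the identity component of the automorphism group of an Artinian complete intersection is solvable. This statement, conjectured by Halperin, is due to Kraft--Procesi \cite{KP87} in the homogeneous case and to Schulze \cite{Sch10} for all local algebras; see also \cite{Per14}.

Let $T\subseteq W_{d,d}$ be an integral closed subscheme dominating $\Spec\mathbb Z$. By the Lie--Kolchin theorem, the geometric generic algebra $A$ over $T$ has a complete flag whose stabilizer in $\Aut(A)$ has the same dimension as $\Aut(A)$. Spread this flag out over an integral scheme of finite type dominating $T$. The fiber dimensions of both group schemes are constant on a dense open subset. It follows that $\Aut(A')^0_{\red}$ preserves a complete flag, and so is solvable, for every geometric point $A'$ of a dense open subset of $T$. By Noetherian induction, the exceptions lie over finitely many primes.
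\end{proof}

\begin{proposition}\label{prop: Lefschetz}
Let $\operatorname{char}k=p>0$, and let $(B,\fm)$ be a complete local $k$-algebra which is a domain of dimension $m$. Let $\delta_1,\ldots,\delta_c\in\fm$, where $c\leq m-3$, and set
$$ D:=(V(\delta_1,\ldots,\delta_c)\cap B^\circ)_{\red}. $$
If $\EE$ is a vector bundle on $B^\circ$ and $\EE|_D$ is trivial, then $\EE$ is virtually trivial.
\end{proposition}

\begin{proof}
We may assume that $c\geq1$. Let $r$ be the rank of $\EE$. Write $K_j$ for the Koszul complex on $\delta_1,\ldots,\delta_j$, placed in degrees $-j,\ldots,0$, and $K(\delta^b)$ for the Koszul complex on $\delta_1^b,\ldots,\delta_c^b$.

We first arrange that $\EE$ is trivial over $K_c$. For every $a$ there is $b\geq a$ such that $K(\delta^b)\to K(\delta^a)$ is zero on cohomology in negative degrees \cite[II, Lemme~9]{SGA2}. For complexes with cohomology in degrees $-c,\ldots,-1$, a composite of $c$ morphisms that vanish on cohomology is zero in the derived category; see \cite[Lemma~3.2]{Bha12}. Hence $\tau_{\leq-1}K(\delta^b)\to K_c$ is zero for some $b$. Put $\mathfrak a:=(\delta_1^b,\ldots,\delta_c^b)$. We obtain a morphism
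$$ B/\mathfrak a\to K_c $$
in the derived category which induces the natural projection on $H^0$.

A sufficiently high power of the Frobenius of $V(\mathfrak a)\cap B^\circ$ factors through $D$. Since $B\subseteq B^{1/p}$ is a finite extension, we may replace $\EE$ by a Frobenius pullback and assume that $\EE/\mathfrak a\EE$ is free over $\OO/\mathfrak a\OO$. A basis then gives hypercohomology classes
$$ s_1,\ldots,s_r\in H^0(B^\circ,\EE\otimes K_c) $$
whose images form a basis of $\EE/(\delta_1,\ldots,\delta_c)\EE$. Using the multiplication on $K_c$, they define a morphism $K_c^{\oplus r}\to\EE\otimes K_c$ in the derived category of $B^\circ$. On cohomology sheaves it is multiplication by this basis. Those sheaves are killed by all the $\delta_i$, so
\begin{equation}\label{eq: Koszul trivial}
\EE\otimes K_c\simeq K_c^{\oplus r}.
\end{equation}

For $0\leq j\leq c$, set
$$ M_j:=H^1(B^\circ,\EE\otimes K_j\otimes\OO^+). $$
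We claim that every $M_j$ vanishes. Since $j+1\leq m-2$, (A) gives
$$ H^1(B^\circ,K_j\otimes\OO^+)=0. $$
Together with \eqref{eq: Koszul trivial}, this shows that $M_c=0$. For $x\in\fm$, the bundle $\EE$ is projective over $B[1/x]$. Clearing denominators, we see that a power of $x\cdot\mathrm{id}_\EE$ factors through a free sheaf of finite rank. This power of $x$ therefore kills each $M_j$. Now $K_{j+1}$ is the cone of $\delta_{j+1}:K_j\to K_j$, so the sequence
$$ M_j\xrightarrow{\delta_{j+1}}M_j\to M_{j+1} $$
is exact. If $M_{j+1}=0$, then $\delta_{j+1}$ is both surjective and nilpotent on $M_j$. The claim follows by descending induction.

The same long exact sequences now show that the maps
$$ H^0(B^\circ,\EE\otimes K_j\otimes\OO^+)\to H^0(B^\circ,\EE\otimes K_{j+1}\otimes\OO^+) $$
are surjective. Thus $s_1,\ldots,s_r$ lift to sections of $\EE\otimes\OO^+$. These lifts are defined over a finite extension $B'$, and they form a basis at every point of $V(\delta_1,\ldots,\delta_c)\cap B'^\circ$.

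Suppose that their determinant vanishes somewhere on $B'^\circ$. The closure of its zero locus in $\Spec B'$ has dimension at least $m-1$. It therefore meets $V(\delta_1,\ldots,\delta_c)$ in dimension at least $m-1-c>0$, a contradiction. Hence the lifts trivialize $\EE$ on $B'^\circ$.
\end{proof}

\section{Proofs of the main results}

\subsection{The triviality criterion}

In this subsection, $\operatorname{char}k>0$ and $R=k[[t_1,\ldots,t_n]]$. Let $B$ be a domain of dimension $z$ which is a finite $R$-algebra, not necessarily containing $R$. After a general linear change of coordinates, $B$ is a finite extension of
$$ T:=k[[t_1,\ldots,t_z]]. $$
We denote the image of $t_i$ in $B$ by $\bar t_i$.

\begin{lemma}\label{lem: line bundles}
Assume that $B^\circ\to R^\circ$ is radicial and that $2z\geq n+3$. Then every line bundle $L$ on $B^\circ$ is virtually trivial.
\end{lemma}

\begin{proof}
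Let $B_1$ be the normalization of $T$ in a finite normal field extension containing $B$. Put $G:=\Aut(B_1/T)$, let $\pi:B_1^\circ\to B^\circ$ be the natural map, and set $L_1:=\pi^*L$.

Fix $g\in G$, and consider the $n-z\leq z-3$ elements
$$ \delta_i:=g(\bar t_i)-\bar t_i\qquad(z<i\leq n). $$
Let $D\subseteq B_1^\circ$ be their reduced zero locus. On $D$, the morphisms $\pi$ and $\pi\circ g$ have the same composite with $B^\circ\to R^\circ$. This last map is radicial and separated, and $D$ is reduced, so $\pi=\pi\circ g$ on $D$. Thus $g^*L_1\otimes L_1^{-1}$ is trivial on $D$. By Proposition~\ref{prop: Lefschetz}, it is virtually trivial.

On the other hand, $\bigotimes_{g\in G}g^*L_1$ is represented by a $G$-invariant divisor. The group $G$ is transitive on the primes of $B_1$ above a given prime of $T$. A positive multiple of this divisor is therefore pulled back from $T$, and it is principal because $T$ is factorial.

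Combining these facts, we find $N\geq1$ and a finite extension $B_2$ of $B_1$ such that $L^{\otimes N}$ is trivial on $B_2^\circ$. The scheme of $N$-th roots of a trivializing section is finite and surjective over $B_2^\circ$, and $L$ is trivial on it. A reduced irreducible component dominating $B_2^\circ$ gives the required extension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: criterion}]
For~(1), let $\EE$ be the vector bundle. Replace $B$ by a finite extension over which $\EE$ is trivial, and choose $T$ as above. The ring
$$ B_1:=B\otimes_TR=B[[t_{z+1},\ldots,t_n]] $$
is a finite extension of $R$. The multiplication map $B_1\to B$ is a map of $R$-algebras, and its kernel is generated by the $n-z\leq n-3$ elements $t_i-\bar t_i$ with $i>z$. By Proposition~\ref{prop: Lefschetz}, $\EE$ is virtually trivial on $B_1^\circ$, and hence on $R^\circ$.

By (C), the map
$$ H^i(R^\circ,\EE)\to H^i(R^\circ,\EE\otimes\OO^+) $$
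is a filtered colimit of injections. By (A), its target vanishes for $1\leq i\leq n-2$. The finite reflexive $R$-module $\Gamma(R^\circ,\EE)$ therefore has depth $n$, so it is free.

For~(2), let $P\to B^\circ$ be an $H$-torsor. We first reduce its structure group to $H^0$. Let $Y$ be a reduced irreducible component of the finite \'etale cover $P/H^0\to B^\circ$. Then $Y=B_1^\circ$ for a finite extension $B_1$ of $B$. The ring $B_1\otimes_RB_1$ is the quotient of $B_1\widehat\otimes_kB_1$ by $n\leq2z-2$ elements. By (B), its punctured spectrum $Y\times_{R^\circ}Y$ is connected. Since $Y\to R^\circ$ is finite and unramified, its diagonal is an open and closed immersion, and hence an isomorphism. Thus $Y\to R^\circ$ is a finite monomorphism, that is, a closed immersion. It follows that $Y\simeq B^\circ$. So $P/H^0$ has a section, and we may assume that $H$ is connected.

The scheme $H/H_{\red}$ is now finite with a single point. Hence $P/H_{\red}\to B^\circ$ is finite, surjective and radicial, and
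$$ (P/H_{\red})_{\red}=B_2^\circ $$
for a finite extension $B_2$ of $B$. Over $B_2^\circ$, the structure group reduces to the smooth connected solvable group $H_{\red}$.

Let $U$ be the unipotent radical of $H_{\red}$. The quotient $H_{\red}/U$ is a split torus, so the induced torsor is a tuple of line bundles on $B_2^\circ$. By Lemma~\ref{lem: line bundles}, the structure group reduces to $U$ after a finite extension. The group $U$ is a successive extension of copies of $\mathbb G_a$. Torsors under $\mathbb G_a$ are classified by $H^1(\OO)$. Since $z\geq3$, (A) shows that each such class dies in a finite extension. Induction on $\dim U$ proves~(2).

For the last assertion, apply~(2) to the group of invertible upper triangular matrices, and then apply~(1).
\end{proof}

\subsection{The most degenerate fibers}

\begin{proposition}\label{prop: stratum}
Let $R=k[[t_1,\ldots,t_n]]$ and $e\geq1$. Let $\cA$ be a locally free sheaf of commutative algebras of rank $d$ on $R^\circ$ whose geometric fibers belong to $W_{d,e}$. Assume that $n\geq e(d-1)+2$. Then there are a prime $\fp\subseteq R$ of height at most $e(d-1)$ and an algebra $A\in W_{d,e}(k)$ such that, for $B:=R/\fp$, the scheme of algebra isomorphisms
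$$ \operatorname{Isom}(A\otimes_k\OO_{B^\circ},\cA|_{B^\circ}) $$
is an fppf $\Aut(A)$-torsor over $B^\circ$.
\end{proposition}

\begin{proof}
Put $G:=\mathrm{GL}_d$ and $W:=(W_{d,e})_k$. Let $F\to R^\circ$ be the frame bundle of $\cA$. The structure constants define a $G$-equivariant morphism $\gamma:F\to W$. Among the reduced closed $G$-stable subschemes of $W$ that meet $\gamma(F)$, choose a minimal one, $V$. Since $G$ is connected, $V$ is irreducible. By construction,
\begin{equation}\label{eq: minimal}
\gamma(F)\text{ meets no proper closed $G$-stable subset of }V.
\end{equation}

The set $\gamma^{-1}(V)$ is the preimage of a nonempty closed subset $Z\subseteq R^\circ$. By \eqref{eq: minimal}, it maps into the smooth locus of $V$. Since $V$ contains an orbit, Lemma~\ref{lem: moduli}(1) shows that, near its smooth points, $V$ is cut out in $W$ by at most $e(d-1)$ equations. Pull these equations back along local sections of $F$. By Krull's theorem, each component of $Z$ has codimension at most $e(d-1)$. Let $\fp$ be the generic point of one component. Then $B=R/\fp$ has dimension at least two, and $\gamma$ maps the reduced scheme $F|_{B^\circ}$ into $V$.

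We claim that $V$ has a dense orbit. Otherwise, Rosenlicht's theorem \cite[Theorem~2]{Ros56} gives a nonconstant $G$-invariant rational function $j$ on $V$. The locus where $j$ is not regular is a proper closed $G$-stable subset. So is the closure of $\{j=a\}$ for each $a\in k$. By \eqref{eq: minimal}, $j\circ\gamma$ descends to a regular function $u$ on $B^\circ$ such that $u-a$ vanishes nowhere, for every $a\in k$.

The function $u$ extends to an element of the normalization of $B$. This is a local domain of dimension at least two with residue field $k$. For some $a\in k$, the element $u-a$ lies in its maximal ideal, and so vanishes somewhere on its punctured spectrum. This contradiction proves the claim.

Let $G\cdot A\simeq G/\Aut(A)$ be the dense orbit. By \eqref{eq: minimal}, $F|_{B^\circ}$ maps into it. Locally on $B^\circ$, the scheme of isomorphisms in the statement is then a pullback of the torsor $G\to G/\Aut(A)$.
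\end{proof}

\subsection{The complete intersection theorem}

\begin{proof}[Proof of Theorem~\ref{thm: char p}]
Take $p_0(d)$ from Lemma~\ref{lem: moduli}, and put $e:=\epsilon(S)$. Since $d\geq2$, we have $e\geq1$. The ring $S$ is catenary and satisfies $(S_2)$, so it is equidimensional \cite[5.10.9]{EGA}.

Let $t_1,\ldots,t_n$ be general $k$-linear combinations of minimal generators of the maximal ideal of $S$. They generate a reduction of this ideal. Hence $S$ is a finite module of rank $d$ over $R:=k[[t_1,\ldots,t_n]]$. As an $R$-algebra, $S$ is generated by $\operatorname{embdim}S-n$ elements.

Let $\cA$ be the sheaf of algebras on $R^\circ$ associated with $S$. Since $S^\circ$ is Cohen--Macaulay, miracle flatness shows that $\cA$ is locally free. Its geometric fibers are complete intersections, because $R$ is regular and the local rings of $S^\circ$ are complete intersections. An Artinian local complete intersection of embedding dimension $r$ has length at least $2^r$. Therefore all geometric fibers of $\cA$ belong to $W_{d,e}$.

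Choose $B$ and $A$ as in Proposition~\ref{prop: stratum}. We have
$$ 2\dim B\geq2n-2e(d-1)\geq n+3. $$
By Lemma~\ref{lem: moduli}(2) and Theorem~\ref{thm: criterion}(2), there are a finite extension $B'$ of $B$ and an isomorphism of algebras
\begin{equation}\label{eq: constant family}
\cA|_{B'^\circ}\simeq A\otimes_k\OO_{B'^\circ}.
\end{equation}
We may take $B'$ normal. By Theorem~\ref{thm: criterion}(1), the vector bundle $\cA$ is trivial. Since $\operatorname{depth}S\geq2$, we have $S=\Gamma(R^\circ,\cA)$. Thus $S$ is free over $R$.

Now $S\otimes_RB'$ and $A\otimes_kB'$ are free over the normal ring $B'$, which has dimension at least two. Taking global sections in \eqref{eq: constant family} gives an isomorphism of $B'$-algebras
$$ S\otimes_RB'\simeq A\otimes_kB'. $$
Reducing modulo the maximal ideal of $B'$, we obtain $S/(t_1,\ldots,t_n)\simeq A$. The $t_i$ form a regular sequence on $S$ and $A$ is a complete intersection, so $S$ is a complete intersection.
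\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Adjoin to the ground field elements of $S$ that lift a transcendence basis of the residue field. Then $S$ is the local ring at a closed point of a scheme of finite type over a field $K$ of characteristic zero. Extending scalars to $\overline K$ and localizing changes neither the hypotheses nor the conclusion. We may thus assume that $K$ is algebraically closed and that $S=\OO_{X,x}$, with $X$ affine and $x\in X(K)$. After shrinking $X$, it satisfies $(S_2)$ and $X\setminus\{x\}$ is a local complete intersection.

Suppose that $S$ is not a complete intersection. Spread $(X,x)$ out to a flat scheme $\mathcal X$ of finite type, with a section, over a finitely generated subring $\Lambda\subseteq K$. After inverting a nonzero element of $\Lambda$, we may assume the following.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.5em]
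\item The geometric fibers satisfy $(S_2)$ and are local complete intersections away from the section. This follows from constructibility \cite[\S9.9 and \S19.3]{EGA}.
\item Their Hilbert--Samuel functions at the section equal that of $S$. This follows from generic freeness for the associated graded algebra along the section.
\end{enumerate}
The points at which the fibers of $\mathcal X$ are not local complete intersections form a closed set. It contains the generic point of the section, and hence the whole section.

Choose a closed point of $\Spec\Lambda$ of residue characteristic at least $p_0(d)$. Let $S'$ be the completed local ring of the geometric fiber at the section. It has the same dimension, multiplicity and embedding dimension as $S$, and it has depth at least two. Since formal fibers are regular here, the local rings of $S'^\circ$ are complete intersections. But $S'$ is not a complete intersection, contrary to Theorem~\ref{thm: char p}.

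The last assertion follows from the inequality
$$ 2d\log_2d\geq2\epsilon(S)(d-1)+2. \qedhere $$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: purity}]
The ring $S:=\OO_{X,\eta}$ is unmixed and not regular, so $d\geq2$. We may therefore assume that $\dim S\geq2$. Then $\operatorname{depth}S\geq2$, and by the choice of $\eta$ every local ring of $S^\circ$ is a complete intersection. Theorem~\ref{thm: main} gives the bound.
\end{proof}

\begin{remark}\label{rem: sharpness}
For $d\geq3$, the cone over the Segre embedding of $\PP^1\times\PP^{d-1}$ is a normal isolated singularity of multiplicity $d$ and dimension $d+1$. It is not Gorenstein, so the threshold in Theorem~\ref{thm: main} must grow at least linearly in $d$. The depth hypothesis is also needed, as two copies of $\mathbb A^n$ meeting transversally at one point show.
\end{remark}

\begin{remark}\label{rem: characteristic}
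The restriction on the characteristic in Theorem~\ref{thm: char p} is used only through Lemma~\ref{lem: moduli}(2), and our proof does not make $p_0(d)$ explicit. That lemma does need a restriction: in characteristic $p$, the group $\mathrm{GL}_2$ acts faithfully on $k[x,y]/(x^p,y^p)$.
\end{remark}

\section{Further applications}\label{sec: applications}

In this section the ground field is $\mathbb C$.

\subsection{Isolated analytic singularities}

\begin{corollary}\label{cor: analytic}
Let $(X,x)$ be a normal isolated analytic singularity of dimension $n\geq2$ and multiplicity $d\geq2$. If $n>2d\log_2d$, then $(X,x)$ is a complete intersection. Consequently,
$$ d\geq\frac{n}{2\log_2n} $$
whenever $(X,x)$ is not Gorenstein, is not smoothable, or has a link that is not $(n-2)$-connected.
\end{corollary}

\begin{proof}
By Artin's algebraization theorem \cite[Theorem~3.8]{Art69}, the completion of $\OO_{X,x}$ is also the completion of the local ring of an algebraic variety at a normal isolated singular point. Multiplicity and the complete intersection property depend only on the completion, so Theorem~\ref{thm: main} gives the first assertion.

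An isolated complete intersection singularity is Gorenstein and smoothable, and its link is $(n-2)$-connected \cite{Ham71}. In each of the listed cases we therefore have $n\leq2d\log_2d$. This gives the stated inequality if $d\leq n$, and the inequality is clear if $d>n$.
\end{proof}

\subsection{Polarized varieties}

The graded case of Theorem~\ref{thm: main} reads as follows.

\begin{corollary}\label{cor: polarized}
Let $Y$ be a normal projective variety of dimension $n$ with local complete intersection singularities. Let $L$ be an ample and globally generated line bundle with $d:=(L^n)\geq2$. If $n\geq2d\log_2d$, then the section ring
$$ S:=\bigoplus_{j\geq0}H^0(Y,L^{\otimes j}) $$
is the quotient of a weighted polynomial ring by a homogeneous regular sequence.
\end{corollary}

\begin{proof}
The ring $S$ is normal of dimension $n+1$. The complement of the vertex in $\Spec S$ is a $\mathbb G_m$-bundle over $Y$, so it is a local complete intersection. Any $n+1$ sections of $L$ without a common zero form a system of parameters of multiplicity $d$. Hence the multiplicity of $S$ at the vertex is at most $d$. If it equals one, the vertex is regular. Otherwise Theorem~\ref{thm: main} applies. In both cases $S$ is a complete intersection at the vertex, and the assertion follows because $S$ is positively graded.
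\end{proof}

\begin{thebibliography}{99}

\bibitem{Art69}
M.~Artin,
\emph{Algebraic approximation of structures over complete local rings},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{36} (1969), 23--58.

\bibitem{Bar75}
W.~Barth,
\emph{Submanifolds of low codimension in projective space},
in \emph{Proceedings of the International Congress of Mathematicians (Vancouver, 1974)}, vol.~1, 1975, pp.~409--413.

\bibitem{BV74}
W.~Barth and A.~Van de Ven,
\emph{A decomposability criterion for algebraic $2$-bundles on projective spaces},
Invent. Math. \textbf{25} (1974), 91--106.

\bibitem{BEL91}
A.~Bertram, L.~Ein, and R.~Lazarsfeld,
\emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties},
J. Amer. Math. Soc. \textbf{4} (1991), 587--602.

\bibitem{Bha12}
B.~Bhatt,
\emph{Derived splinters in positive characteristic},
Compos. Math. \textbf{148} (2012), 1757--1786.

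\bibitem{BdJ14}
B.~Bhatt and A.~J.~de Jong,
\emph{Lefschetz for local Picard groups},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{47} (2014), 833--849.

\bibitem{DP16}
A.~Deopurkar and A.~Patel,
\emph{Vector bundles and finite covers},
arXiv:1608.01711.

\bibitem{Fle85}
H.~Flenner,
\emph{Babylonian tower theorems on the punctured spectrum},
Math. Ann. \textbf{271} (1985), 153--160.

\bibitem{FH79}
W.~Fulton and J.~Hansen,
\emph{A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings},
Ann. of Math. (2) \textbf{110} (1979), 159--166.

\bibitem{GL80}
T.~Gaffney and R.~Lazarsfeld,
\emph{On the ramification of branched coverings of $\mathbf P^n$},
Invent. Math. \textbf{59} (1980), 53--58.

\bibitem{EGA}
A.~Grothendieck,
\emph{\'El\'ements de g\'eom\'etrie alg\'ebrique. IV},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{20}, \textbf{24}, \textbf{28}, \textbf{32} (1964--1967).

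\bibitem{SGA2}
A.~Grothendieck,
\emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)},
North-Holland, Amsterdam, 1968.

\bibitem{Hal14}
M.~Halic,
\emph{Vector bundles on projective varieties whose restriction to ample subvarieties split},
arXiv:1401.4732.

\bibitem{Ham71}
H.~Hamm,
\emph{Lokale topologische Eigenschaften komplexer R\"aume},
Math. Ann. \textbf{191} (1971), 235--252.

\bibitem{Har74}
R.~Hartshorne,
\emph{Varieties of small codimension in projective space},
Bull. Amer. Math. Soc. \textbf{80} (1974), 1017--1032.

\bibitem{Hoc73}
M.~Hochster,
\emph{Contracted ideals from integral extensions of regular rings},
Nagoya Math. J. \textbf{51} (1973), 25--43.

\bibitem{HH92}
M.~Hochster and C.~Huneke,
\emph{Infinite integral extensions and big Cohen--Macaulay algebras},
Ann. of Math. (2) \textbf{135} (1992), 53--89.

\bibitem{Hor64}
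G.~Horrocks,
\emph{Vector bundles on the punctured spectrum of a local ring},
Proc. London Math. Soc. (3) \textbf{14} (1964), 689--713.

\bibitem{Hun82}
C.~Huneke,
\emph{A remark concerning multiplicities},
Proc. Amer. Math. Soc. \textbf{85} (1982), 331--332.

\bibitem{Hun85}
C.~Huneke,
\emph{Criteria for complete intersections},
J. London Math. Soc. (2) \textbf{32} (1985), 19--30.

\bibitem{KP87}
H.~Kraft and C.~Procesi,
\emph{Graded morphisms of $G$-modules},
Ann. Inst. Fourier (Grenoble) \textbf{37} (1987), no.~4, 161--166.

\bibitem{Laz80}
R.~Lazarsfeld,
\emph{A Barth-type theorem for branched coverings of projective space},
Math. Ann. \textbf{249} (1980), 153--162.

\bibitem{Per14}
A.~Perepechko,
\emph{On solvability of the automorphism group of a finite-dimensional algebra},
J. Algebra \textbf{403} (2014), 445--458.

\bibitem{Poo08}
B.~Poonen,
\emph{The moduli space of commutative algebras of finite rank},
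J. Eur. Math. Soc. \textbf{10} (2008), 817--836.

\bibitem{Ros56}
M.~Rosenlicht,
\emph{Some basic theorems on algebraic groups},
Amer. J. Math. \textbf{78} (1956), 401--443.

\bibitem{Sch10}
M.~Schulze,
\emph{A solvability criterion for the Lie algebra of derivations of a fat point},
J. Algebra \textbf{323} (2010), 2916--2921.

\end{thebibliography}
\end{document}
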